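\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\hP}{\widehat P}

\title{Exact tests of composite hypotheses via complex resampling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A test of a composite hypothesis is similar if its rejection probability equals the nominal level under every distribution in the hypothesis. We study what this requirement costs in large samples. For an arbitrary hypothesis, we characterize the asymptotically linear statistics that an asymptotically negligible randomization can make exactly standard normal, under the whole hypothesis and at every sample size. As a consequence, similarity costs no asymptotic power at the regular points of hypotheses defined by polynomial equations, whether or not a complete sufficient statistic helps. We obtain efficient similar tests in the incomplete exponential families of Wijsman and Linnik, and efficient confidence intervals with exact coverage for every $U$-statistic parameter with a bounded kernel. On finite sample spaces we identify all limiting local power functions of similar tests, including those at singular points. The construction is a bootstrap with complex weights.
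\end{abstract}

\section{Introduction}

For a simple hypothesis against a simple alternative, the Neyman--Pearson lemma provides a test with two properties. It is most powerful and, thanks to randomization, its probability of type I error is exactly $\alpha$.

For a composite hypothesis the two properties come apart. The duality theory of Krafft and Witting \cite{KW}, Cvitani\'c and Karatzas \cite{CK} and Rudloff and Karatzas \cite{RK} describes optimal tests through least favorable priors; see \cite{LRR} for undominated families. Such a test is guaranteed to exhaust its level only almost everywhere with respect to the prior.

Neyman and Pearson \cite{NP} originally asked for best \emph{similar} tests, which have rejection probability $\alpha$ throughout the hypothesis. Similarity is what makes a $p$-value uniform and a confidence level exact, and unbiasedness forces it on the boundary of the hypothesis. When the hypothesis has a boundedly complete sufficient statistic, conditioning solves the problem \cite{LS}. Beyond that case, similar or unbiased tests were constructed by Lehmann \cite{L51}, Wijsman \cite{W}, Linnik and his school \cite{Lin}, and McCormack \cite{McC}, but these works give no general way of attaining the asymptotic power bound. The general procedures that do attain it, such as $C(\alpha)$ tests \cite{N59} and the bootstrap \cite{Ber}, are only approximately similar.

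We show that exactness and efficiency can be had together, and we identify the obstruction in the cases where they cannot. Here is the simplest instance. Student's statistic can be randomly perturbed so that it is \emph{exactly} standard normal, for every $n$ and every law on $[-1,1]$ with mean zero. The perturbation does not use the law, and it tends to zero in probability whenever the variance is positive.

Section~\ref{s2} sets up the problem. Section~\ref{s3} derives an upper bound for similar tests by duality, and Section~\ref{s4} proves that it is attained. Exponential families and singular hypotheses are treated in Section~\ref{s5}, and Section~\ref{s6} compares the results with earlier work.

\section{Similar tests of composite hypotheses}\label{s2}

Let $X_1,\dots,X_n$ be independent with common law $P$ on a measurable space $(\Omega,\mathcal F)$, and let $\hP$ be their empirical measure. We write $Pf=\int f\,dP$ and
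\[
S_n(f)=n^{-1/2}\sum_{i=1}^n f(X_i).
\]
The space of centered square-integrable functions is $L^2_0(P)$. The standard normal distribution function is $\Phi$, and $z_\alpha=\Phi^{-1}(1-\alpha)$ for $\alpha\in(0,1)$. By $N_V$ we denote a centered Gaussian vector with covariance $V$, independent of everything else, and $N=N_I$.

The hypothesis $\cP$ is any nonempty set of probability measures on $\Omega$; it need not be dominated. A test $\varphi:\Omega^n\to[0,1]$ is \emph{similar} of level $\alpha$ if
\begin{equation}\label{similar}
P^n\varphi=\alpha\qquad\text{for all }P\in\cP .
\end{equation}
A \emph{randomized statistic} is a measurable function of the sample and of an independent uniform variable $U$. We call it a \emph{pivot} if its law is standard normal on $\R^r$ under every $P\in\cP$. A pivot yields similar tests at all levels.

A \emph{form} of degree $d$ is a functional $g(\mu)=\int u\,d\mu^{\otimes d}$ with a bounded, real, measurable kernel $u$. It is defined for every complex measure $\mu$. A \emph{polynomial} is a finite sum of forms. Products of polynomials are polynomials, and vector or matrix polynomials are understood entrywise. Multiplying terms by powers of $\mu(\Omega)$ shows that every polynomial agrees, on probability measures, with a form of any sufficiently high degree. Put
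\[
g'_\mu(x)=\partial_\epsilon\, g(\mu+\epsilon\delta_x)\big|_{\epsilon=0},\qquad
\dot g_P=g'_P-Pg'_P,\qquad
\Sigma(P)=P[\dot g_P\dot g_P^{\top}].
\]
The influence function $\dot g_P$ depends only on the values of $g$ at probability measures, and $\Sigma$ is a matrix polynomial. A form of degree $d$ satisfies $Pg'_P=d\,g(P)$. We use the standard expansion of a $V$-statistic with bounded kernel,
\begin{equation}\label{mises}
\sup_P\ \E_P\big|\sqrt n\,(g(\hP)-g(P))-S_n(\dot g_P)\big|^2=O(1/n).
\end{equation}

Polynomials enter because the power function $P\mapsto P^n\varphi$ of any test is one. Let $\cJ$ be the set of real polynomials that vanish on $\cP$. For $P\in\cP$ define
\begin{equation}\label{normal}
\cN(P)=\text{the closure in }L_0^2(P)\text{ of }\{\dot g_P: g\in\cJ\},
\end{equation}
and let $\Pi$ be the orthogonal projection onto this subspace. Its orthogonal complement $\cN(P)^\perp$ in $L^2_0(P)$ is the analogue of the Zariski tangent space of $\cP$.

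\section{Duality}\label{s3}

Since (\ref{similar}) consists of equalities, its multipliers are \emph{signed} priors. If $\varphi$ is similar, $Q$ is an alternative and $\lambda$ is a finitely supported signed measure on $\cP$, then
\[
Q^n\varphi\le\Big(Q^n-\int P^n\,\lambda(dP)\Big)^+(\Omega^n)+\alpha\lambda(\cP).
\]
The right side is the dual functional of \cite{RK} without the constraint $\lambda\ge0$. Dropping that constraint can change everything. If $\Omega$ has three points and $\cP$ is the arc $p_2=e^{p_1}/10$, $0<p_1<1/2$, then no nonzero polynomial in $(p_1,p_2)$ vanishes on $\cP$. Every similar test therefore has constant power.

The space (\ref{normal}) measures this effect locally. For $s\in L^2_0(P)$ and $g(Q)=Q^nu$ we have $P[\dot g_Ps]=\sqrt n\,\E_P[uS_n(s)]$. Hence $s\in\cN(P)^\perp$ if and only if
\begin{equation}\label{orth}
\E_P[u\,S_n(s)]=0\quad\text{for all $n$ and all bounded $u$ with $Q^nu=0$ on $\cP$.}
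\end{equation}
If $\cP$ is dominated, the Hahn--Banach theorem turns this into the statement that each $S_n(s)P^n$ is a limit in total variation of signed mixtures of the $Q^n$, $Q\in\cP$.

The quantity $\E_P[\varphi S_n(s)]$ is the slope of the local power function in the direction $s$. For similar $\varphi$ and any real $c$, (\ref{orth}) gives
\[
\E_P[\varphi S_n(s)]=\E_P[\varphi S_n(\Pi s)]\le\E_P(S_n(\Pi s)-c)^++\alpha c .
\]
Taking $c=z_\alpha\|\Pi s\|$ and applying the central limit theorem, we get the weak duality
\begin{equation}\label{weak}
\limsup_{n\to\infty}\ \sup_{\varphi\text{ similar}}\E_P[\varphi S_n(s)]\le\Phi'(z_\alpha)\|\Pi s\| .
\end{equation}

Now consider paths $(P_t)$ with $P_0=P$ that are differentiable in quadratic mean. The score of a path lying in $\cP$ belongs to $\cN(P)^\perp$. We call $P$ \emph{regular} if such scores are dense in $\cN(P)^\perp$. For instance, suppose $\cP=\{g=0\}$ for a vector polynomial $g$, and $\Sigma(P)$ is invertible. By the implicit function theorem, every bounded centered $s$ orthogonal to $\dot g_P$ is the score of a path $(1+ts+c(t)\cdot\dot g_P)P$ in $\cP$, with $c(t)=O(t^2)$. So $P$ is regular, and $\cN(P)$ is spanned by the components of $\dot g_P$.

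At a regular $P$, any sequence of tests of level $\alpha$, similar or not, satisfies
\begin{equation}\label{envelope}
\limsup_{n\to\infty}P^n_{1/\sqrt n}\,\varphi_n\le\Phi(\|\Pi s\|-z_\alpha)
\end{equation}
along a path with score $s$. Indeed, the Neyman--Pearson lemma, applied against a path in $\cP$ with score $s_0$, gives the bound $\Phi(\|s-s_0\|-z_\alpha)$; see \cite[Chapters 7, 15 and 25]{vdV}.

Our task is to attain (\ref{weak}) and (\ref{envelope}) with similar tests. The following example shows the mechanism.

\begin{example}\label{ex}
Let $\cP$ consist of all laws on $[-1,1]$ with mean zero. Replacing $X_i$ by a coin with success probability $(1+X_i)/2$ yields an exact binomial test. Its asymptotic relative efficiency is $PX_1^2$, which can be arbitrarily small. Consider instead a smooth probability density $k$ with integrable derivatives, a constant $a$, and
\[
q(t\mid X)=\prod_{i=1}^n\Big(1-\frac{aX_i}{\sqrt n}\,\frac{d}{dt}\Big)k(t).
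\]
This function has integral one, and $\E_Pq(t\mid X)=k(t)$ for every $P\in\cP$. If it is nonnegative, a variable $T$ drawn from it has density exactly $k$ throughout $\cP$. To second order, the product shifts $k$ by $an^{-1/2}\sum X_i$ and removes Gaussian noise of variance $a^2n^{-1}\sum X_i^2$. We should therefore choose $k$ so that nearly all of its spread can be removed in this way without losing positivity.
\end{example}

\section{Results}\label{s4}

The main theorem provides one sequence of pivots that works at many points of $\cP$ at once. The following assumption is automatic when $\cP_0$ is a single point and $\psi_P$ is any vector of orthonormal functions in $L^2_0(P)$.

\begin{assumption}\label{ass}
The set $\cP_0\subseteq\cP$ is an increasing union of sets $\mathcal K_j$ that are compact in total variation. For each $P\in\cP_0$ we are given $\psi_P\in L^2_0(P)^r$ with $P[\psi_P\psi_P^\top]=I$. For a measure $R$ dominating $\cP_0$, the map $P\mapsto\psi_P\,(dP/dR)^{1/2}$ is continuous from each $\mathcal K_j$ into $L^2(R)^r$.
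\end{assumption}

\begin{theorem}[Exact pivots]\label{main}
Let $\cP$ be arbitrary. Under Assumption~\ref{ass}, the following are equivalent.
\begin{enumerate}
\item[(i)] For every $P\in\cP_0$, the components of $\psi_P$ belong to $\cN(P)$.
\item[(ii)] There are randomized statistics $Z_n$, exactly standard normal for every $n$ and under every $P\in\cP$, such that
\[
Z_n=S_n(\psi_P)+o_P(1)\qquad\text{for every }P\in\cP_0 .
\]
\end{enumerate}
\end{theorem}

For a real parameter, the pivots can be made monotone in its hypothesized value.

\begin{theorem}[Exact confidence bounds]\label{conf}
Let $\vartheta(P)=P^du$ be a real form of degree $d\ge1$. Put $\sigma^2(P)=P\dot\vartheta_P^2$ and $b=\|u\|_\infty+1$. For every $n\ge d$ there are randomized statistics $Z_n(\tau)$, continuous and strictly decreasing in $\tau\in[-b,b]$, with the following properties.
\begin{enumerate}
\item[(i)] Under every probability measure $P$ on $\Omega$, $Z_n(\vartheta(P))$ is standard normal.
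\item[(ii)] The test $1\{Z_n(\tau)>z_\alpha\}$ is strictly unbiased: for all $P$, $\tau$ and $\alpha$, its rejection probability minus $\alpha$ has the sign of $\vartheta(P)-\tau$.
\item[(iii)] Let $L_\alpha=\inf\{\tau:Z_n(\tau)\le z_\alpha\}\wedge b$. Then
\[
\Pr\nolimits_P\big(L_\alpha<\vartheta(P)\big)=1-\alpha\qquad\text{for all $P$ and all $n\ge d$.}
\]
Moreover, for each $\sigma_0>0$, uniformly over $P$ with $\sigma(P)\ge\sigma_0$,
\[
L_\alpha=\vartheta(\hP)-z_\alpha\,\sigma(P)/\sqrt n+o_P(n^{-1/2}).
\]
\end{enumerate}
\end{theorem}

The proofs rest on three lemmas. Let $\zeta_1,\dots,\zeta_n$ be independent of each other and of the sample, each of the form $2e^{\mathrm i\omega}$, where $\omega$ has density $(1+\cos\omega)/(2\pi)$ on $[-\pi,\pi]$. Then
\begin{equation}\label{moments}
|\zeta_i|=2,\qquad\E\zeta_i=1,\qquad\E\zeta_i^j=0\quad(j\ge2).
\end{equation}
We resample with these weights, setting
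\[
\hP_\zeta=\frac1n\sum_{i=1}^n\zeta_i\delta_{X_i},\qquad m_\zeta=\frac1n\sum_{i=1}^n\zeta_i .
\]
The symbol $\E_*$ denotes expectation over the weights and any auxiliary Gaussian variables, with the sample held fixed. The law of the weights is invariant under conjugation. Hence $\E_*F(G(\hP_\zeta))$ is real whenever $G$ is a polynomial and $F$ is an entire function that is real at real points.

\begin{lemma}\label{identity}
For every vector polynomial $G$, every entire function $F$ and every $P$,
\[
\E_P\E_*F(G(\hP_\zeta))=\E F(G(m_\zeta P)).
\]
\end{lemma}

\begin{proof}
The arguments of $F$ are bounded, so we can expand $F$ in a power series. It is therefore enough to prove $\E_P\E_*g(\hP_\zeta)=\E g(m_\zeta P)$ for a form $g$, say of degree $d$ and with kernel $u$. We have
\[
g(\hP_\zeta)=n^{-d}\sum_{i_1,\dots,i_d}\zeta_{i_1}\cdots\zeta_{i_d}\,u(X_{i_1},\dots,X_{i_d}).
\]
By (\ref{moments}), only tuples of distinct indices contribute to the expectation, which is thus $n^{-d}n(n-1)\cdots(n-d+1)\,g(P)$. The same computation with $u=1$ identifies this as $\E m_\zeta^d\,g(P)$.
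\end{proof}

The next lemma says that complex resampling acts like Gaussian noise of negative variance.

\begin{lemma}\label{cancel}
Let $\theta$ be an $\R^r$-valued polynomial, $A$ a real polynomial, and $L>0$. For an arbitrary sample put
\[
W=\sqrt n\,\big(\theta(\hP_\zeta)-\theta(\hP)\big),\qquad M=\hP\big[\theta'_{\hP}\,\theta_{\hP}'^{\top}\big].
\]
Then every entire function $f$ on $\C^r$ with $|f(z)|\le e^{L|z|}$ satisfies
\[
\big|\E_*[A(\hP_\zeta)f(W+N_M)]-A(\hP)f(0)\big|\le Cn^{-1/2}.
\]
The constant $C$ depends only on $r$, on $L$, and on bounds for the degrees and kernels of $\theta$ and $A$.
\end{lemma}

\begin{proof}
Put $\xi_i=\zeta_i-1$ and $a_i=\theta'_{\hP}(X_i)$; both are bounded. Expanding $\theta$ around $\hP$ gives $W=W_1+\Delta$ with $W_1=n^{-1/2}\sum\xi_ia_i$. The remainder $\Delta$ is a finite sum of terms
\[
n^{1/2-j}\sum_{i_1,\dots,i_j}\xi_{i_1}\cdots\xi_{i_j}\,c_{i_1\dots i_j},\qquad j\ge2,
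\]
with bounded coefficients. In the expected squared modulus of such a term, a tuple of $2j$ indices contributes only if no index occurs exactly once. There are $O(n^j)$ such tuples, so $\E_*|\Delta|^2\le C/n$. The same count gives $\E_*|A(\hP_\zeta)-A(\hP)|^2\le C/n$.

Changing one weight changes $W$ and $W_1$ by at most $Cn^{-1/2}$, and their means are bounded. Apply the bounded differences inequality \cite{McD} to the real and imaginary parts of their coordinates. It shows that $\E_*e^{c|W|}$ and $\E_*e^{c|W_1|}$ are uniformly bounded for each fixed $c$. By Cauchy's estimates, the derivatives of $f$ of order at most three are bounded by $Ce^{L|z|}$. The mean value and Cauchy--Schwarz inequalities now let us replace $A(\hP_\zeta)$ by $A(\hP)$, and $W$ by $W_1$, at a cost of $Cn^{-1/2}$.

Realize $N_M$ as $n^{-1/2}\sum\gamma_ia_i$ with independent standard normal $\gamma_i$, and put $V_j=n^{-1/2}\sum_{i\le j}(\xi_i+\gamma_i)a_i$. Since $\E\xi_i^2=-1$,
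\[
\E(\xi_i+\gamma_i)=\E(\xi_i+\gamma_i)^2=0 .
\]
Because $f$ is holomorphic, Taylor's formula gives
\[
|\E_*f(V_j)-\E_*f(V_{j-1})|\le Cn^{-3/2}\,\E_*e^{L|V_{j-1}|}\le Cn^{-3/2}.
\]
Sum over $j$, noting that $V_0=0$ and $V_n=W_1+N_M$.
\end{proof}

\begin{lemma}[Exact central limit theorem]\label{clt}
Let $g$ be an $\R^r$-valued polynomial. There are randomized statistics $Z_n$ such that:
\begin{enumerate}
\item[(a)] $Z_n$ is standard normal for every $n$ and every $P$ with $g(P)=0$;
\item[(b)] for each $C_0$, we have $\Sigma(P)^{1/2}Z_n-\sqrt n\,g(\hP)\to0$ in probability, uniformly over all $P$ such that $\sqrt n\,g(P)=\Sigma(P)^{1/2}v$ for some $|v|\le C_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\delta\in(0,1)$. Until the last step, constants may depend on $\delta$.

\smallskip\noindent$\bullet$ \emph{Normalizing $g$.} Choose a real polynomial $h$ in one variable with
\[
(x+2\delta)^{-1/2}\le h(x)\le(x+\delta)^{-1/2}
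\]
on a compact interval $[0,x_0]$ containing the eigenvalues of all the $\Sigma(P)$. Let $G$ be a form, of degree $D\ge1$, that agrees with $h(\Sigma(P))g(P)$ on probability measures. Then $|g(P)|\le C|G(P)|$, and
\[
G'_P=\dot G_P+D\,G(P)=h(\Sigma(P))\dot g_P+O(|G(P)|)
\]
in the supremum norm, uniformly in $P$. Consequently
\begin{equation}\label{MG}
P[G'_PG_P'^\top]=h(\Sigma(P))^2\Sigma(P)+O(|G(P)|).
\end{equation}
Since $xh(x)^2\le x_0/(x_0+\delta)<1$, there is $\epsilon_0>0$ such that this matrix is $\preceq I$ when $|G(P)|\le\epsilon_0$. It is bounded for all $P$.

Take $B>\sup_P|G(P)|$ and an integer $\nu\ge1$, and define the polynomial map
\[
\rho(y)=y\int_0^1\big(1-t^2\,y\cdot y/B^2\big)^\nu\,dt .
\]
For real $y$ with $|y|<B$, its Jacobian is symmetric. The radial eigenvalue is $(1-|y|^2/B^2)^\nu$, and any other eigenvalue equals the displayed integral. These lie in $(0,1]$ and tend to zero as $\nu\to\infty$, uniformly in $|y|\ge\epsilon_0$. Thus, for a sufficiently large $\nu$, the polynomial $\theta=\rho\circ G$ satisfies
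\begin{equation}\label{contract}
P[\theta'_P\theta_P'^\top]\preceq I\qquad\text{for every probability measure }P .
\end{equation}
Also $\rho(y)=y+O(|y|^3)$ at the origin. If $g(P)=0$, homogeneity of $G$ gives $\theta(zP)=0$ for all $z\in\C$.

\smallskip\noindent$\bullet$ \emph{Choosing the density.} The function $(z-\sin z)/z^3$ is entire and bounded in modulus by $Ce^{|\operatorname{Im}z|}/(1+|z|^2)$. On the real line it is at least $c/(1+z^2)$, with $c>0$. Let $Y\in\R^r$ have independent coordinates with densities proportional to it. For $0\preceq V\preceq I$, let $k_V$ be the density of $\delta Y+N_V$, which extends to an entire function. Put $w(t)=\prod_j(1+t_j^2)^{-1}$. The inequality $1+(s+t)^2\le2(1+s^2)(1+t^2)$ shows that, uniformly in $V$,
\begin{equation}\label{kernel}
k_V(t)\ge c\,w(t),\qquad|k_V(t+z)|\le C\,w(t)\,e^{L|z|}\qquad(t\in\R^r,\ z\in\C^r).
\end{equation}
Write $k=k_I$ and define
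\begin{equation}\label{q}
q(t\mid X)=\E_*\,k\big(t-\sqrt n\,\theta(\hP_\zeta)\big).
\end{equation}
The function $z\mapsto\int k(t+z)\,dt$ is entire and equals one on $\R^r$, hence everywhere. So $\int q(t\mid X)\,dt=1$.

\smallskip\noindent$\bullet$ \emph{Positivity and exactness.} Let $W$ and $M$ be as in Lemma~\ref{cancel}. By (\ref{contract}) we have $M\preceq I$, so $k(z)=\E_*k_{I-M}(z-N_M)$. Put $t_0=t-\sqrt n\,\theta(\hP)$ and apply Lemma~\ref{cancel} to $f(z)=k_{I-M}(t_0-z)/(Cw(t_0))$. Using both bounds in (\ref{kernel}), we find for any fixed polynomial $A$ that
\begin{equation}\label{relative}
\E_*\big[A(\hP_\zeta)\,k(t-\sqrt n\,\theta(\hP_\zeta))\big]
=\big(A(\hP)+O(n^{-1/2})\big)\,k_{I-M}\big(t-\sqrt n\,\theta(\hP)\big),
\end{equation}
uniformly in $t$ and in the sample.

With $A=1$, this shows that (\ref{q}) is a positive probability density for all samples, once $n$ is large. Use $U$ to draw $T$ from it. If $g(P)=0$, Lemma~\ref{identity} gives $\E_Pq(t\mid X)=k(t)$, so $T$ has exactly the density $k$. This is a product density. Let $K$ be the distribution function of one factor, and apply $\Gamma=\Phi^{-1}\circ K$ to each coordinate. Then $Z=\Gamma(T)$ satisfies (a).

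\smallskip\noindent$\bullet$ \emph{The approximation.} Let $P$ be as in (b), and write $\Sigma=\Sigma(P)$. By (\ref{mises}) and (\ref{MG}), uniformly in such $P$,
\begin{align*}
\sqrt n\,g(\hP)&=S_n(\dot g_P)+\Sigma^{1/2}v+o_P(1),\\
\sqrt n\,\theta(\hP)&=h(\Sigma)\sqrt n\,g(\hP)+o_P(1),\\
M&=h(\Sigma)^2\Sigma+o_P(1).
\end{align*}
By (\ref{relative}), the conditional law of $T$ is within $O(n^{-1/2})$ in total variation of that of $\sqrt n\,\theta(\hP)+N_{I-M}+\delta Y$. Up to vanishing errors, $\Sigma^{1/2}T-\sqrt n\,g(\hP)$ is therefore distributed as
\[
\big(\Sigma^{1/2}h(\Sigma)-I\big)\big(S_n(\dot g_P)+\Sigma^{1/2}v\big)
+\Sigma^{1/2}N_{I-h(\Sigma)^2\Sigma}+\delta\,\Sigma^{1/2}Y .
\]
On $[0,x_0]$ we have $x(1-\sqrt x\,h(x))^2\le x(1-xh(x)^2)\le2\delta$. So the first two terms have second moments at most $2\delta(r+C_0^2)$ and $2\delta r$. The third tends to zero in probability as $\delta\to0$.

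The same representation, together with $h(\Sigma)^2\Sigma\preceq I$, shows that $T$ is asymptotically tight, with bounds independent of $\delta$. As $\delta\to0$, the map $\Gamma$ tends to the identity locally uniformly. Hence
\[
\lim_{\delta\to0}\ \limsup_{n\to\infty}\ \sup_P\ \E_P\big[|\Sigma^{1/2}Z-\sqrt n\,g(\hP)|\wedge1\big]=0
\]
for each $C_0$. Now let $\delta=\delta_n$ decrease to zero slowly enough that the construction is valid for all large $n$, and that these errors tend to zero for each integer $C_0$. For the finitely many remaining $n$, generate a standard normal $Z_n$ from $U$ alone.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Assume (ii), and let $P\in\cP_0$ and $s\in\cN(P)^\perp$. For each coordinate $l$, the function $\E[\sin Z_{n,l}\mid X]$ has mean zero throughout $\cP$. By (\ref{orth}), $\E_P[S_n(s)\sin Z_{n,l}]=0$. By the central limit theorem and uniform integrability, this expectation converges to $e^{-1/2}P[s\,\psi_{P,l}]$. This proves (i).

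Assume (i), and fix $j$. For every polynomial $g$, the map $P\mapsto\dot g_P$ is continuous from total variation to the supremum norm. By Assumption~\ref{ass}, $\|\dot g_P-\psi_P\|_{L^2(P)}$ is then continuous on $\mathcal K_j$. We can thus cover $\mathcal K_j$ by finitely many open sets, on each of which this norm is below $1/j$ for some $g_l\in\cJ^r$.

Let $(\chi_l)$ be a continuous partition of unity subordinate to this cover. By the Stone--Weierstrass theorem, each $\chi_l$ can be approximated uniformly on $\mathcal K_j$ by a polynomial $\widetilde\chi_l$. Then $g=\sum\widetilde\chi_lg_l$ belongs to $\cJ^r$, and $\dot g_P=\sum\widetilde\chi_l(P)\dot g_{l,P}$ for $P\in\cP$. With a good enough approximation,
\[
\sup_{P\in\mathcal K_j}\|\dot g_P-\psi_P\|_{L^2(P)}\le2/j .
\]
In particular $\Sigma(P)^{1/2}=I+O(1/j)$ on $\mathcal K_j$. By (\ref{mises}), the pivots $Z_n^{(j)}$ that Lemma~\ref{clt} provides for this $g$ satisfy
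\[
\limsup_{n\to\infty}\ \sup_{P\in\mathcal K_j}\E_P\big[|Z_n^{(j)}-S_n(\psi_P)|\wedge1\big]=O(1/j).
\]
Take $Z_n=Z_n^{(j_n)}$ with $j_n\to\infty$ sufficiently slowly.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{conf}]
We run the construction of Lemma~\ref{clt} for all $g_\tau=\vartheta-\tau$ at once. They have the same variance $\sigma^2(P)$. Let $H$ be a form that agrees with $h(\sigma^2(P))$ on probability measures, and take
\[
G_\tau(\mu)=H(\mu)\big(\vartheta(\mu)-\tau\mu(\Omega)^d\big),\qquad\theta_\tau=\rho\circ G_\tau .
\]
Degrees and kernel bounds are uniform in $\tau$. So $\rho$, all constants and the sequence $\delta_n$ can be chosen independently of $\tau$.

The conditional distribution function of $T$ is $F_\tau(t\mid X)=\E_*K(t-\sqrt n\,\theta_\tau(\hP_\zeta))$, where $K$ is extended to an entire function. Therefore
\[
\partial_\tau F_\tau(t\mid X)=\sqrt n\,\E_*\big[A_\tau(\hP_\zeta)\,k(t-\sqrt n\,\theta_\tau(\hP_\zeta))\big],
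\]
where $A_\tau(\mu)=\rho'(G_\tau(\mu))H(\mu)\mu(\Omega)^d$. On probability measures $A_\tau$ is bounded below by a positive constant. By (\ref{relative}), $\partial_\tau F_\tau>0$ for all $t$, all $\tau$ and all samples, once $n$ is large. We include this requirement in the choice of $\delta_n$, and set
\[
Z_n(\tau)=\Gamma\big(F_\tau^{-1}(U\mid X)\big).
\]
This is continuous and strictly decreasing in $\tau$, and it satisfies (i).

For the finitely many remaining $n\ge d$, let $Z_n(\tau)$ be the $U$-quantile of
\[
t\longmapsto\Phi(t)+\frac{\tau-u(X_1,\dots,X_d)}{2b}\,\Phi(t)(1-\Phi(t)).
\]
This distribution function is strictly increasing in both $t$ and $\tau$, and its mean is $\Phi(t)$ when $\tau=\vartheta(P)$.

In both cases $\Pr_P(Z_n(\tau)>z_\alpha)$ is strictly decreasing in $\tau$ and equals $\alpha$ at $\vartheta(P)$. This is (ii). The events $\{L_\alpha<\vartheta(P)\}$ and $\{Z_n(\vartheta(P))<z_\alpha\}$ coincide, which gives the coverage in (iii). Finally, for each fixed $c$, Lemma~\ref{clt}(b) gives
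\[
Z_n\big(\vartheta(P)+c\,\sigma(P)/\sqrt n\big)=\sqrt n\,\big(\vartheta(\hP)-\vartheta(P)\big)/\sigma(P)-c+o_P(1),
\]
uniformly over $P$ with $\sigma(P)\ge\sigma_0$. Monotonicity makes this uniform over $c$ in compact sets, and the expansion of $L_\alpha$ follows.
\end{proof}

\begin{corollary}[Strong duality]\label{strong}
Let $\cP$ be arbitrary, $P\in\cP$ and $s\in L^2_0(P)$. Then
\[
\lim_{n\to\infty}\ \sup_{\varphi\text{ similar}}\E_P[\varphi S_n(s)]=\Phi'(z_\alpha)\|\Pi s\| .
\]
There are similar tests whose power at $P_{1/\sqrt n}$, along any path with score $s$, tends to $\Phi(\|\Pi s\|-z_\alpha)$. If $P$ is regular, they are asymptotically most powerful among all tests of level $\alpha$.
\end{corollary}

\begin{proof}
If $\Pi s=0$, use the constant test. Otherwise apply Theorem~\ref{main} with $\cP_0=\{P\}$ and $\psi_P=\Pi s/\|\Pi s\|$, and reject when $Z_n>z_\alpha$. The slope converges by the central limit theorem and uniform integrability. The power converges by Le Cam's third lemma \cite[Chapters 6 and 7]{vdV}. The limits match (\ref{weak}) and (\ref{envelope}).
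\end{proof}

\section{Extensions and ramifications}\label{s5}

\subsection*{Exponential families}

The kernels above are bounded, but Theorem~\ref{main} also covers models with unbounded scores. Consider an exponential family
\[
dP_\eta=e^{\eta\cdot y-a(\eta)}\,dR,
\]
with $\eta$ in an open subset of $\R^m$. Suppose that, for some $\ell$, the sum $Y_\ell=\sum_{i\le\ell}y(X_i)$ has a Lebesgue density that is positive and continuous on a connected open set $O$ and zero elsewhere. Let $\mathcal I_\eta$ be the covariance of $y$.

\begin{theorem}\label{expo}
Let $f:\R^m\to\R^r$ be a polynomial map with Jacobian $J_\eta$, and let $\cP=\{P_\eta:f(\eta)=0\}$. There are pivots $Z_n$ such that, at every point of $\cP$ where $J_\eta$ has rank $r$,
\[
Z_n=S_n(\psi_\eta)+o_P(1),\qquad
\psi_\eta=(J_\eta\mathcal I_\eta^{-1}J_\eta^\top)^{-1/2}J_\eta\mathcal I_\eta^{-1}(y-P_\eta y).
\]
\end{theorem}

\begin{proof}
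The parameters of these points form a $\sigma$-compact set, and Assumption~\ref{ass} holds. Fix such a point and $s\in\cN(P_\eta)^\perp$. By Theorem~\ref{main}, it suffices to show $P_\eta[\psi_\eta s]=0$.

For bounded $u$, sufficiency shows that $u-\E[u\mid Y_n]$ has mean zero under the whole family. By (\ref{orth}), $\sum_{i\le n}s(X_i)$ is therefore a function $F_n(Y_n)$. It follows that
\[
F_\ell(v)+F_\ell(v')=F_{2\ell}(v+v')\qquad\text{for almost all }(v,v')\in O\times O .
\]
The function $F_\ell$ is locally integrable on $O$. Applying $\partial_{v_j}-\partial_{v'_j}$ in the sense of distributions shows that its partial derivatives are constant. So $F_\ell$ is affine, and $s=c\cdot(y-P_\eta y)$ for some $c\in\R^m$.

We now use Wijsman's device \cite{W}. Write the density of $Y_\ell$ as $e^{\eta\cdot v-\ell a(\eta)}p(v)$. Let $\chi\ge0$ be smooth, nonzero and compactly supported in $O$. The functions $u_j=(f_j(-\partial)\chi)(Y_\ell)/p(Y_\ell)$ are bounded. Integration by parts gives, for every parameter $\eta'$,
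\[
P_{\eta'}^\ell u_j=f_j(\eta')\,e^{-\ell a(\eta')}\int e^{\eta'\cdot v}\chi(v)\,dv .
\]
This vanishes on $\cP$. By (\ref{orth}), so does its derivative at $\eta$ in the direction $c$. Hence $J_\eta c=0$, which is equivalent to $P_\eta[\psi_\eta s]=0$.
\end{proof}

Thus $|Z_n|^2$ is exactly $\chi^2_r$ under the whole hypothesis. At points of full rank it differs from Wilks's statistic by $o_P(1)$ \cite[Chapter 16]{vdV}. After clearing denominators, this covers all polynomial restrictions on the mean and covariance of a nondegenerate Gaussian vector.

\begin{remark}[Redundant equations]
Let $\cP$ be the zero set of a vector polynomial $g$ whose components may be redundant, as the minors defining a contingency table of low rank are. Fix an integer $c\le r$. Use the first $\lfloor\sqrt n\rfloor$ observations to estimate $\Sigma$, and let $\widehat\Pi$ project onto $c$ leading eigenvectors of the estimate. Construct $Z$ from the other observations by Lemma~\ref{clt}. By independence, $|\widehat\Pi Z|^2$ is exactly $\chi^2_c$ throughout $\cP$. Wherever $\Sigma(P)$ has rank $c$, it equals $n\,g(\hP)^\top\Sigma(P)^+g(\hP)+o_P(1)$, where $\Sigma^+$ is the pseudoinverse. So Wald's test has an exact version in every algebraic model for a table, log-linear or not.
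\end{remark}

\begin{remark}[Scope of Theorem~\ref{conf}]
The theorem applies to means, variances and covariances of bounded variables, and to Kendall's tau. It also applies to $\Pr(X<X')+\frac12\Pr(X=X')$ for two arbitrary independent samples, which is the nonparametric Behrens--Fisher problem. Samples with sizes in a fixed rational ratio are handled by grouping observations.

The restriction to polynomials is forced. If a strictly unbiased test $\varphi$ exists at some sample size $d$, then the hypothesis is $\{P:P^d\varphi\le\alpha\}$. Theorem~\ref{conf} then supplies strictly unbiased tests that are efficient at every boundary point where the power function of $\varphi$ has a nonzero influence function.
\end{remark}

\subsection*{Singular points}

At a singular point of $\cP$, slopes need not determine the attainable power. On a finite sample space we can describe it completely.

Let $\Omega$ have $m+1$ points, all charged by $P\in\cP$. Choose $y:\Omega\to\R^m$ with $Py=0$ and $P[yy^\top]=I$. In the coordinate $v=Qy$ we have $Q=(1+v\cdot y)P$, and $\cJ$ becomes an ideal of ordinary polynomials in $v$. Let $\cJ_k$ be the space of homogeneous parts of degree $k$ of those $g\in\cJ$ that have no terms of lower degree. Then $\bigoplus_k\cJ_k$ is the ideal of the algebraic tangent cone of $\cP$ at $P$. The \emph{local power function} of a test $\varphi_n$ is its power at $v=s/\sqrt n$:
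\[
\beta_n(s)=\E_P\Big[\varphi_n\prod_{i=1}^n\big(1+s\cdot y(X_i)/\sqrt n\big)\Big],\qquad s\in\R^m .
\]

\begin{theorem}\label{sing}
A function $\beta$ on $\R^m$ is a pointwise limit of local power functions of similar tests of level $\alpha$ if and only if both of the following hold.
\begin{enumerate}
\item[(i)] $\beta(s)=\E\varphi(s+N)$ for some test $\varphi$ on $\R^m$.
\item[(ii)] For every $k\ge0$, the term $b_k$ of degree $k$ in the Taylor series of $b=\beta-\alpha$ at zero belongs to $\cJ_k$.
\end{enumerate}
These conditions also hold for limits along subsequences.
\end{theorem}

\begin{proof}
\emph{Necessity.} Condition (i) is the asymptotic representation theorem \cite[Theorem 15.1]{vdV}. For complex $s$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{montel}
|\beta_n(s)|\le(1+|s|^2/n)^{n/2}\le e^{|s|^2/2}.
\end{equation}
By Montel's theorem, the Taylor coefficients of $\beta_n$ converge to those of $\beta$.

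Fix $k_0$, and truncate all members of $\cJ$ at degree $k_0$. The resulting space has a basis $(e_j)$ whose parts of lowest degree, $e_j^0$ of degree $k_j$, form a basis of $\bigoplus_{k\le k_0}\cJ_k$. The truncation of $\beta_n-\alpha$ is a linear combination of the polynomials $n^{k_j/2}e_j(s/\sqrt n)$. These converge to the linearly independent polynomials $e_j^0$. So the truncation of $b$ lies in the span of the $e_j^0$, which proves (ii).

\smallskip\noindent\emph{Sufficiency.} By (\ref{montel}) and a diagonal argument, the set of attainable limits is closed under pointwise convergence. We may therefore approximate $\beta$. For an entire function $B$ put
\[
B^\flat(x)=\E B(x+\mathrm iN).
\]
Suppose $|B(s)|\le Ce^{\lambda|\operatorname{Im}s|^2/2}$ with $\lambda<1$. Then the mean value property gives $\E B^\flat(s+N)=B(s)$ for real $s$.

\smallskip\noindent$\bullet$ \emph{Localizing.} Fix $c\in(0,1)$ and $a>0$. Given $X=s+N$ and an independent copy $N'$ of $N$, the vectors
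\[
X'=cX+\sqrt{1-c^2}\,N',\qquad X''=\sqrt{1-c^2}\,X-cN'
\]
are independent. The variable $(\varphi(X')-\alpha)e^{-a|X''|^2/2}$ lies in $[-\alpha,1-\alpha]$ and has mean $B_c(s)$, where
\[
B_z(s)=(1+a)^{-m/2}\,b(zs)\,e^{-\epsilon\,s\cdot s/2},\qquad\epsilon=\frac{a(1-c^2)}{1+a}<1-c^2 .
\]
Since $B_c\to b$ as $a\to0$ and $c\to1$, it is enough to attain $\alpha+B_c$.

By (i), $|b(s)|\le e^{|\operatorname{Im}s|^2/2}$. For $z\in\C$ put $\lambda(z)=(\operatorname{Re}z)^2/(1-\epsilon)+(\operatorname{Im}z)^2/\epsilon$. The Cauchy--Schwarz inequality gives, for $x,x'\in\R^m$,
\begin{equation}\label{ellipse}
|B_z(x+\mathrm ix')|\,e^{-|x'|^2/2}\le\exp\big\{-\tfrac12(1-\lambda(z))\big(\epsilon|x|^2+(1-\epsilon)|x'|^2\big)\big\}.
\end{equation}
The ellipse $\{\lambda(z)<1\}$ contains $[0,c]$, and on it $B_z^\flat$ belongs to $C_0(\R^m)$. By completeness of the Gaussian shift family, $B_c^\flat(X)$ is the conditional expectation given $X$ of the variable above. Hence $-\alpha\le B_c^\flat\le1-\alpha$.

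\smallskip\noindent$\bullet$ \emph{Approximating within the ideal.} Let $\pi$ be a finite signed measure that annihilates every $(b_ke^{-\epsilon s\cdot s/2})^\flat$. By (\ref{ellipse}), the function $z\mapsto\int B_z^\flat\,d\pi$ is holomorphic on the ellipse. All its Taylor coefficients at zero vanish, so it vanishes at $c$. By the Hahn--Banach theorem, $B_c^\flat$ is a uniform limit of functions $(p\,e^{-\epsilon s\cdot s/2})^\flat$, where $p=\sum_kp_k$ is a finite sum with $p_k\in\cJ_k$.

On Fourier transforms, $\flat$ is multiplication by $e^{|\xi|^2/2}$, while the transform of $e^{-\epsilon|s|^2/2}$ is a multiple of $e^{-|\xi|^2/(2\epsilon)}$. Since $\epsilon<1$, cutting off the latter smoothly at a large radius changes $(p\,e^{-\epsilon s\cdot s/2})^\flat$ by a uniformly small amount. Thus, for each $\delta>0$, there are such a $p$ and a real Schwartz function $\chi$ with compactly supported Fourier transform for which
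\[
B=p\chi\quad\text{satisfies}\quad\|B^\flat-B_c^\flat\|_\infty\le\delta .
\]

\smallskip\noindent$\bullet$ \emph{Returning to finite samples.} Choose $g_k\in\cJ$ with homogeneous parts $g_{kj}$, $k\le j\le D$, where $g_{kk}=p_k$. Extend it to the form $g_k(\mu)=\sum_jg_{kj}(\mu y)\,\mu(\Omega)^{D-j}$, and set
\[
f_n(X)=\sum_kn^{k/2}\,\E_*\big[g_k(\hP_\zeta)\,\chi(\sqrt n\,\hP_\zeta y)\big].
\]
By Lemma~\ref{identity}, $Q^nf_n=0$ for every $Q\in\cP$.

Let $S=S_n(y)$ and $M=\hP[yy^\top]$. For a Schwartz function $F$ with compactly supported Fourier transform, put $F_M(z)=\E_*F(z+\mathrm iN_M)$. Its transform is that of $F$ multiplied by $e^{\xi\cdot M\xi/2}$. It follows that $\E_*F_M(z+N_M)=F(z)$. Moreover, uniformly over bounded $M$ and real $x$,
\[
|F_M(x+z)|\le Ce^{L|z|},\qquad|F_M(x)|\le\frac C{1+|x|},\qquad|F_M(x)-F^\flat(x)|\le C\|M-I\| .
\]
We can write
\[
f_n=\sum_{k,j}n^{(k-j)/2}\,\E_*\big[m_\zeta^{D-j}\,(g_{kj}\chi)(\sqrt n\,\hP_\zeta y)\big].
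\]
Apply Lemma~\ref{cancel} to each term, with $\theta(\mu)=\mu y$, $A(\mu)=\mu(\Omega)^{D-j}$ and $f$ a constant multiple of $(g_{kj}\chi)_M(S+\cdot)$. This gives $f_n=B_M(S)+O(n^{-1/2})$, uniformly in the sample.

The matrix $M$ is an affine function of $\hP y$, so $M=I+O(|S|/\sqrt n)$. Treating the cases $|S|\le n^{1/4}$ and $|S|>n^{1/4}$ separately, we obtain $f_n=B^\flat(S)+O(n^{-1/4})$ uniformly. Let $\gamma=(1+2\delta/\min(\alpha,1-\alpha))^{-1}$. For large $n$, the function $\alpha+\gamma f_n$ takes values in $[0,1]$, so it is a similar test. By the central limit theorem its local power tends to $\alpha+\gamma B(s)$. This is within $O(\delta)$ of $\alpha+B_c(s)$, and $\delta$ was arbitrary.
\end{proof}

Let $\Lambda$ be the space of real polynomials $\lambda$ on $\R^m$ with $\E[\lambda(N)p^\flat(N)]=0$ for all $p\in\bigcup_k\cJ_k$. Its elements play the role of likelihood ratios of signed priors on the tangent cone.

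\begin{corollary}
For every $s\in\R^m$,
\[
\lim_{n\to\infty}\ \sup_{\varphi_n\text{ similar}}\beta_n(s)
=\inf_{\lambda\in\Lambda}\Big\{\E\big(e^{s\cdot N-|s|^2/2}-\lambda(N)\big)^++\alpha\,\E\lambda(N)\Big\}.
\]
\end{corollary}

\begin{proof}
The Hermite expansion of $\varphi-\alpha$ is $\sum_kb_k^\flat$. So condition (ii) says that $\E[(\varphi(N)-\alpha)\lambda(N)]=0$ for all $\lambda\in\Lambda$. By Theorem~\ref{sing} and (\ref{montel}), the limit exists and equals
\[
\sup_\varphi\ \inf_{\lambda\in\Lambda}\ \E\big[\varphi(N)\,e^{s\cdot N-|s|^2/2}-(\varphi(N)-\alpha)\lambda(N)\big].
\]
The tests on $\R^m$ form a convex weak-$*$ compact set, so the minimax theorem \cite{Sion} lets us exchange the supremum and the infimum.
\end{proof}

For example, on the cusp $v_2^2=v_1^3$ the spaces $\cJ_k$ consist of the multiples of $s_2^2$. The limiting power of a similar test must equal $\alpha$, with zero gradient, along the whole $s_1$-axis, although the hypothesis is tangent to only half of that axis. By Theorem~\ref{sing}, there is no other restriction.

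\section{Comparisons and conclusion}\label{s6}

Rudloff and Karatzas \cite{RK} treat the inequality constraint on the level at a fixed sample size, and obtain a least favorable prior under compactness assumptions. Signed priors occur in their dual space but are excluded by that constraint. Under the equality constraint (\ref{similar}) they are admitted. Corollary~\ref{strong} shows that, for local slopes, their only asymptotic effect is to replace the tangent space of the hypothesis by $\cN(P)^\perp$.

Wijsman \cite{W} and Linnik \cite{Lin} construct similar tests for polynomial hypotheses in exponential families. We use Wijsman's construction only to identify $\cN(P)$; the efficiency in Theorem~\ref{expo} comes from Theorem~\ref{main}. Exact efficient tests were known in special cases, for example Scheff\'e's test \cite{Sch} for the Gaussian Behrens--Fisher problem. For discrete models, McCormack \cite{McC} characterizes the existence of unbiased tests by separating polynomials. To our knowledge, the general attainability results above are new.

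In nonparametric problems, Lehmann \cite{L51} obtains unbiased tests by reducing blocks of observations to Bernoulli trials, which loses efficiency as in Example~\ref{ex}. Romano and Wolf \cite{RW} give efficient intervals for a bounded mean with coverage at least $1-\alpha$. Theorem~\ref{conf} gives equality, together with unbiasedness, for every bounded $U$-statistic parameter. The permutation tests of Chung and Romano \cite{CR} are exact when the distributions compared are equal, and asymptotically valid on the rest of the hypothesis. Prepivoting \cite{Ber} and approximate co-sufficient sampling \cite{BJ} reduce the error in the level without removing it.

The construction has several antecedents. The product in Example~\ref{ex} is, after a Fourier transform, the mean-one product in McLeish's proof of the martingale central limit theorem \cite{McL}. Stefanski \cite{Ste} removes Gaussian noise by adding imaginary noise, and Shimodaira \cite{Shi} obtains approximately unbiased tests by extrapolating the bootstrap to variance $-1$. The last step of Lemma~\ref{cancel} is Lindeberg's replacement argument. What we add is the combination of an exact identity at finite $n$ (Lemma~\ref{identity}) with the relative error bound (\ref{relative}), which holds for every sample and so produces a genuine probability density.

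The results have three limitations. First, the procedures are randomized. In general they must be, since a test that is similar on a hypothesis containing a point mass has to randomize. Second, exactness holds at every $n$, but efficiency is established only in the limit, and the proof gives no useful rate. Third, the full power envelope at singular points is obtained only at interior points of a finite simplex. The best rate, and the analogue of Theorem~\ref{sing} on general sample spaces, remain open.

\end{document}
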